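\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem*{MThm}{Main Theorem}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{cor}[Thm]{Corollary}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\X{\mathcal{X}}\def\cL{\mathcal{L}}\def\cR{\mathcal{R}}\def\cK{\mathcal{K}}
\def\bE{\mathbf{E}}\def\bL{\mathbf{L}}\def\bD{\mathbf{D}}\def\bH{\mathbb{H}}
\def\RCD{\mathrm{RCD}}\def\tr{\operatorname{tr}}\def\Spec{\operatorname{Spec}}

\begin{document}

\title[Metric geometry of the moduli of Calabi-Yau cones]
{Gromov-Hausdorff topology and Weil-Petersson current on the moduli of Calabi-Yau cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Odaka's compact moduli space of K-polystable Fano cones is homeomorphic to the space of their Sasaki-Einstein links, endowed with the Gromov-Hausdorff topology of metric spaces with a flow.

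We then show that its CM class is represented by a Weil-Petersson K\"ahler current with continuous potentials. This proves the analytic half of a conjecture of Odaka, and implies the projectivity recently obtained by Apsley. Neither smoothability nor quasi-regularity is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The compact moduli spaces of smoothable K\"ahler-Einstein Fano varieties were found as Gromov-Hausdorff compactifications \cite{DS1,OSS,SSY,Od15,LWX19}. Their CM line bundle carries a continuous metric of semipositive curvature, which extends the Weil-Petersson form \cite{LWX18}. The later algebraic constructions of K-moduli also cover non-smoothable varieties, but they do not describe how the Einstein metrics vary.

For Calabi-Yau cones, Odaka \cite{Od} constructed a proper algebraic space $M_{n,V}$ which parametrizes the $n$-dimensional K-polystable Fano cones of volume density $V$. By \cite{CS,Li21}, its complex points are in bijection with possibly singular Sasaki-Einstein links. He conjectured \cite[\S 3.6]{Od} that the CM $\R$-line bundle is ample, and that its class is represented by a K\"ahler current of Weil-Petersson type. Apsley \cite{Aps} has since proved that $M_{n,V}$ is projective, by algebraic methods and using forthcoming work on weighted K-moduli.

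In this paper we identify the topology of $M_{n,V}$ in metric terms and prove the analytic part of the conjecture. We work over $\C$ and regard $M_{n,V}$ as a reduced analytic space.

\begin{MThm}[cf.\ Theorems \ref{rcd}, \ref{cpt}, \ref{homeo}, \ref{wp}]
Fix $n\ge2$ and $V>0$.
\begin{enumerate}
\item For every $[X]\in M_{n,V}$, the metric completion $S(X)$ of the smooth part of the Sasaki-Einstein link is a non-collapsed $\RCD(2n-2,2n-1)$ space, homeomorphic to the link.
\item The map $[X]\mapsto(S(X),\text{Reeb flow})$ is a homeomorphism of $M_{n,V}$ onto its image, for the Gromov-Hausdorff topology of compact metric spaces with an isometric flow.
\item The minimum of the Ding functional defines a closed current $\omega_{\rm WP}$ on $M_{n,V}$ which represents the CM class. Its local potentials are continuous and strictly plurisubharmonic at every point. In particular, $\omega_{\rm WP}$ is a K\"ahler current.
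\end{enumerate}
\end{MThm}

The analogue of (1) for compact K\"ahler-Einstein spaces is due to Guo-Song-Sturm \cite{GSS}, after Sz\'ekelyhidi \cite{Sze}. An irregular cone has no K\"ahler-Einstein quotient, so we argue directly on the cone. As in \cite{Hon,Sze}, the point is a gradient bound. We obtain it from the fact that the logarithm of the gradient is subharmonic up to the $(1,1)$-part of the Hessian.

For (2) we follow Donaldson-Sun \cite{DS1,DS2}, who treat limits of smooth spaces. We track the singular sets by a holomorphic function, as in \cite{Sze}, and control its vanishing uniformly by log-concavity. The strict positivity in (3) comes from a quantitative form of Berndtsson's curvature formula \cite{B09,B15}, whose constants are uniform thanks to the compactness behind (2).

\section{Preparation}

This section collects the known results that we use. We write $dd^c=\sqrt{-1}\partial\bar\partial$, and abbreviate plurisubharmonic to psh. We use Bedford-Taylor theory \cite{BT} freely, on resolutions and in transversal charts.

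\subsection{Fano cones and their potentials}

A Fano cone is an $n$-dimensional affine klt variety $X=\Spec R$ with a good action of a torus $T$ and a Reeb vector field $\xi$. We take $T$ minimal, so that the flow of $\xi$ is dense in the compact torus $T_c$. The weight decomposition then reads $R=\bigoplus_{d\ge0}R_d$, where $R_0=\C$ and $\xi f=\sqrt{-1}\,d\cdot f$ for $f\in R_d$. The dilation $\delta_\lambda$ acts on $R_d$ by $\lambda^d$.

We normalize $\xi$ so that a generator $\Omega$ of $lK_X$ has degree $ln$, and put $\mu=|\Omega|^{2/l}$. The volume density is $V=\lim_{t\to0}t^n\sum_d e^{-td}\dim R_d$. We write $X^\circ$ for the smooth locus minus the vertex.

Embed $X\subset\C^N$ by homogeneous functions. Let $\rho_0$ be the function on $\C^N$ which is $1$ on the unit sphere and satisfies $\rho_0\circ\delta_\lambda=\lambda^2\rho_0$. It is smooth and strictly psh off the origin.

\begin{defn}
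A \emph{potential} is a $T_c$-invariant psh function $\rho$ such that $\rho\circ\delta_\lambda=\lambda^2\rho$ and $\varphi=\log(\rho/\rho_0)$ is bounded. It is \emph{Calabi-Yau} if $(dd^c\rho)^n$ is a constant multiple of $\mu$. With $\theta=dd^c\log\rho_0$ and $\theta_\varphi=\theta+dd^c\varphi\ge0$, we put
\begin{align*}
\bL(\rho)&=-\frac1n\log\mu\{\rho<1\},\\
\bE(\rho)&=\frac1{n(2\pi)^nV}\sum_{j=0}^{n-1}\int_{X\cap\{\rho_0=1\}}\varphi\,\theta_\varphi^j\wedge\theta^{n-1-j}\wedge d^c\log\rho_0 .
\end{align*}
\end{defn}

Both functionals are monotone and increase by $c$ under $\rho\mapsto e^c\rho$. Hence they are $1$-Lipschitz for the sup norm of $\varphi$.

\begin{Thm}[\cite{CS,HL,Li21}, see also \cite{Ber,LWX21,Ngh}]\label{ytd}
A Fano cone is K-polystable if and only if it has a Calabi-Yau potential $\rho$. Such a $\rho$ is unique up to $T$-equivariant automorphisms, and minimizes $\bL-\bE$. It is smooth on $X^\circ$, where $\omega=\frac12dd^c\rho$ defines a Ricci-flat K\"ahler cone metric $g$ with radius $r=\sqrt\rho$ and Reeb field $\xi$. The volume of $\{r<1\}$ is $V\pi^n/n!$.
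\end{Thm}

Under the dictionary of \cite{Li21}, $\bL-\bE$ is the weighted Ding functional of a quasi-regular quotient. We write $\hat X$ for the completion of $(X^\circ,g)$, with the Riemannian measure extended by zero. It is the metric cone over $S(X)$.

\subsection{The moduli space}\label{sec:mod}

By boundedness \cite{XZ}, the K-semistable cones with given $n,V$ have finitely many possible $T$, $\xi$ and Hilbert functions, and a common index $l$. We fix these data, and write $M\subset M_{n,V}$ for the corresponding open and closed part.

Fix $D$ such that all their rings are generated in degrees $\le D$. Bases of the spaces $R_d$, $0<d\le D$, give an embedding $X\subset\C^N$, and hence a point of a multigraded Hilbert scheme $\bH$. This scheme is closed in a finite product of Grassmannians \cite{HS}. The group $G=\prod_{0<d\le D}{\rm GL}(\dim R_d)$ acts on it.

Odaka's theorem \cite[\S3]{Od} gives a reduced $G$-scheme $B$ of finite type with a monomorphism $B\to\bH$, whose image is the set of points just described. The family $\{X_b\}_{b\in B}$ is $\Q$-Gorenstein. The space $M$ is compact and is a good quotient $q\colon B\to M$, and the closed orbits are the K-polystable ones.

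The analytic topology of $B$ is induced from $\bH$. By the valuative criterion, this amounts to saying that a family over a smooth curve germ, all of whose fibres belong to $B$, is $\Q$-Gorenstein (cf.\ \cite[2.79]{Kol}). That holds because $lK$ is trivial on the generic fibre and the special fibre is an irreducible principal divisor.

\begin{defn}
A pair $(b,\rho)$ is \emph{normalized} if $b\in B$ and $\rho$ is a Calabi-Yau potential on $X_b$ for which the coordinates are orthonormal in $L^2(\{r<1\},g)$. Let $B_0\subset B$ be the set of such $b$.
\end{defn}

By Theorem \ref{ytd}, $q(B_0)=M$, and the fibres of $q|_{B_0}$ are the orbits of the unitary subgroup of $G$.

\subsection{$L^2$-estimates}

Let $g_j$ be homogeneous functions with common zero set $X\setminus X^\circ$. Put $\gamma=\log\sum|g_j|^2-|z|^2-C\le-10$ and $\kappa(t)=1/\log(-t)$. Then
\begin{equation}\label{compl}
\omega_c=dd^c\bigl(2|z|^2+\kappa(\gamma)\bigr)\ge dd^c|z|^2+\kappa''(\gamma)\,d\gamma\wedge d^c\gamma
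\end{equation}
is a complete K\"ahler metric on $X^\circ$. Since $\mu$ defines a flat metric on $K_{X^\circ}$, the theorems of H\"ormander and Skoda hold in the following form \cite[VIII.6, VIII.9]{Dem}.

\begin{itemize}
\item[(H)] Let $\Psi$ be smooth and strictly psh on $X^\circ$, and let $u\in L^2(e^{-\Psi}\mu)$ be smooth. Its holomorphic projection $h$ satisfies
\[\int|u-h|^2e^{-\Psi}\mu\le\int|\bar\partial u|^2_{dd^c\Psi}\,e^{-\Psi}\mu.\]
\item[(S)] Let $F=(F_j)$ and $h$ be holomorphic, with $F$ nowhere zero on $X^\circ$ and $I=\int|h|^2|F|^{-2n-4}e^{-\rho}\mu<\infty$. Then $h=\sum F_jh_j$ with $h_j$ holomorphic and $\sum\int|h_j|^2|F|^{-2n-2}e^{-\rho}\mu\le(n+1)I$.
\end{itemize}
Holomorphic functions on $X^\circ$ extend to $X$ by normality. So if $\Psi$ is $T_c$-invariant and $u$ has the weight of $R_d$, then $h\in R_d$ in (H). In particular, $h$ is constant when $u$ is invariant.

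\subsection{Metric measure spaces}

\begin{itemize}
\item[(R1)] Consider a complete metric measure space of polynomial volume growth. Suppose that $W^{1,2}$ is a Hilbert space, and that Sobolev functions with $|\nabla u|\le1$ are $1$-Lipschitz. It is $\RCD(0,2n)$ if and only if
\[\frac12\int|\nabla u|^2\Delta\zeta\ge\int\zeta\Bigl(\frac{(\Delta u)^2}{2n}+\langle\nabla u,\nabla\Delta u\rangle\Bigr)\]
for all $u,\zeta\in D(\Delta)$ with $\Delta u\in W^{1,2}$, $\zeta\ge0$ and $\zeta,\Delta\zeta\in L^\infty$ \cite{EKS,AMS}. A cone is $\RCD(0,2n)$ if and only if its link is $\RCD(2n-2,2n-1)$ \cite{Ket}.
\item[(R2)] $\RCD(0,2n)$ spaces satisfy the Bishop-Gromov, Poincar\'e and mean value inequalities, and the Cheng-Yau gradient estimate \cite{Jia}. The non-collapsed ones (those whose measure is $\mathcal H^{2n}$) with a lower volume bound form a compact class. In this class volumes converge and tangent cones are metric cones \cite{DG}.
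\item[(R3)] A non-collapsed limit of relatively compact Ricci-flat balls is smooth outside a closed set of Hausdorff codimension $\ge4$, and the convergence is smooth there \cite{And,CC,CN}.
\end{itemize}

The distance between compact metric spaces with isometric flows, $(S,\phi_t)$ and $(S',\phi'_t)$, is the infimum over correspondences $\sim$ of
\[\sup\bigl\{|d(\phi_tx,y)-d'(\phi'_tx',y')| : x\sim x',\ y\sim y',\ |t|\le1\bigr\}.\]
By the Arzel\`a-Ascoli theorem, it is a metric on isomorphism classes.

\section{Gromov-Hausdorff moduli of Calabi-Yau cones}

\subsection{Estimates near the singular set}

Fix a cone $X$ with a Calabi-Yau potential $\rho$. The constants in this subsection and the next depend on $X$.

\begin{prop}\label{psi}
There is a smooth function $\psi\ge1$ on $X^\circ$ with $|\nabla\psi|\le e^{C\psi}$ such that, for all $t$, the set $\{\psi\le t,\ r\le t\}$ is compact and $\int_{r<t}|\nabla\psi|^2<\infty$.
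\end{prop}

\begin{proof}
Let $Y\to X\setminus0$ be a $T$-equivariant log resolution obtained by blow-ups over the singular locus. The quotient $Q=Y/\langle\delta_2\rangle$ is a compact complex manifold. Let $E\subset Q$ be the exceptional set. Call a form \emph{basic} if it is invariant under $T_c$ and dilations and is killed by contraction with $\xi$ and $J\xi$.

Put $m=n-1$ and $\alpha=d\log\rho_0\wedge d^c\log\rho_0$. For a basic $(2m-1)$-form $\beta$ we have $\beta\wedge d\alpha=0$, so $\int_Qd\beta\wedge\alpha=0$. We may therefore integrate by parts as on a compact K\"ahler $m$-fold.

Take an effective relatively anti-ample divisor with support $E$. Let $\ell\le-1$ be a small multiple of the logarithm of the norm of its section, for a suitable invariant metric. Then $\vartheta=\theta+dd^c\ell$ and $\theta+3dd^c\ell$ extend across $E$ as smooth, transversally positive, basic forms. We put
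\[\psi=-\ell+\log(1+1/\rho).\]
The gradient of the second summand is at most $2/r$. So it suffices to prove
\begin{equation}\label{two}
\int_{Q\setminus E}d\ell\wedge d^c\ell\wedge\theta_\varphi^{m-1}\wedge\alpha<\infty,\qquad\theta_\varphi\ge e^{C\ell}\vartheta .
\end{equation}

\emph{The integral.} The function $\ell_t=\max(\ell,-t)$ is bounded and $\theta$-psh. Let $I_k=\int d\ell_t\wedge d^c\ell_t\wedge\theta_\varphi^k\wedge\theta^{m-1-k}\wedge\alpha$. Then
\[|I_k-I_{k-1}|=\Bigl|\int\varphi\,(dd^c\ell_t)^2\wedge\theta_\varphi^{k-1}\wedge\theta^{m-1-k}\wedge\alpha\Bigr|\le4\sup|\varphi|\int\theta^m\wedge\alpha .\]
The singular locus has dimension $\le n-2$, so $\theta^{m-1}\wedge\alpha$ restricts to zero on each component $\{y_j=0\}$ of $E$. The integrand of $I_0$ is thus $O(1+\sum|y_j|^{-1})$. Hence $I_{m-1}$ is bounded independently of $t$.

\emph{The lower bound.} We adapt the Laplacian estimate of Tsuji and P\u aun (cf.\ \cite[Appendix B]{BBEGZ}). The Calabi-Yau equation can be written as
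\[\theta_\varphi^m=e^{\varphi+P^+-P^-}\vartheta^m,\]
with $P^\pm$ basic and smooth off $E$, $dd^cP^\pm\ge-C\vartheta$, and $C\ell\le P^\pm\le\ell+C$. Indeed, put the positive discrepancy terms in $P^+$, put the negative ones and $(n+1)\varphi$ in $P^-$, and add $\ell$ to both.

Let $P_\epsilon^+$ be a regularized maximum of $P^+$ and $(m+2)\log\epsilon$, and let $P^-_\epsilon$ be one of $P^-$ and $\log\epsilon$. These functions are smooth on $Q$, and they agree with $P^\pm$ on any compact subset of $Q\setminus E$ for small $\epsilon$. They satisfy $P^\pm_\epsilon\le C$ and $dd^cP_\epsilon^\pm\ge-C\vartheta$.

On a compact Hermitian manifold, the equation $(\omega_Q+dd^cu)^n=e^{u+F}\omega_Q^n$ has a unique smooth solution for each smooth $F$ \cite{Che}. We apply this to $\omega_Q=\theta+\epsilon\vartheta+\alpha$. By uniqueness the solution is basic when $F$ is. We get $u=u_\epsilon$ with
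\[\omega'=\theta+\epsilon\vartheta+dd^cu>0,\qquad\omega'^m=e^{u+P^+_\epsilon-P^-_\epsilon}\vartheta^m .\]
The minimum of $u-\varphi-\epsilon\ell$ is attained off $E$. There $\omega'\ge\theta_\varphi+\epsilon\vartheta/2$, so for small $\epsilon$
\[e^{u+P_\epsilon^+}\ge e^{\varphi+P^+}+\epsilon(\epsilon/2)^m\ge e^{\varphi+P_\epsilon^+}.\]
Hence $u\ge\varphi+\epsilon\ell$ everywhere. The total mass of $\omega'^m\wedge\alpha$ tends to that of $\theta_\varphi^m\wedge\alpha$, so $u\to\varphi$ in $L^1_{\rm loc}(Q\setminus E)$. Compactness of quasi-psh functions then gives $u\le C$.

Let $h=\tr_\vartheta\omega'$. The Aubin-Yau inequality reads
\[\Delta_{\omega'}\log h\ge h^{-1}\Delta_\vartheta(u+P^+_\epsilon-P^-_\epsilon)-C\tr_{\omega'}\vartheta.\]
Since $\tr_\vartheta\beta\le h\tr_{\omega'}\beta$ for $\beta\ge0$, it yields $\Delta_{\omega'}(\log h+P^-_\epsilon)\ge-C\tr_{\omega'}\vartheta$. Also $\omega'=(1+\epsilon)\vartheta+dd^c(u-\ell)$ off $E$. So for large $A$ we have $\tr_{\omega'}\vartheta\le C$ at the maximum of $\log h+P_\epsilon^--A(u-\ell)$. There $h\le Ce^{u+P^+_\epsilon-P^-_\epsilon}$, and since $u-\ell\ge\varphi$, the maximum is at most $C$.

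Thus $h\le e^{-C\ell}$, and $\theta_\varphi\le e^{-C\ell}\vartheta$ in the limit. The equation for $\theta_\varphi^m$ now gives the second part of \eqref{two}.
\end{proof}

\subsection{Ricci lower bound}

\begin{Thm}\label{rcd}
$\hat X$ is a non-collapsed $\RCD(0,2n)$ space, and $S(X)$ is a non-collapsed $\RCD(2n-2,2n-1)$ space.
\end{Thm}

\begin{proof}
Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\eta=\chi(r/s)\chi(\psi/t)$. We always let $t\to\infty$ first, and then $s\to\infty$. These cutoffs show that $C_c^\infty(X^\circ)$ is dense in $H^1=\{u:u,\nabla u\in L^2(X^\circ)\}$. So $W^{1,2}(\hat X)=H^1$, and the hypotheses of (R1) hold.

By density, it is enough to prove the inequality of (R1) for $u=(1-\Delta)^{-1}f$ with $0\ne f\in C_c^\infty(X^\circ)$. Note that $|u|\le\sup|f|$.

\emph{Step 1: $dd^cu\in L^2$.} Let $u_\epsilon=(1-\Delta_\epsilon)^{-1}f$ for the complete metric $\omega_\epsilon=\omega+\epsilon\omega_c$. Its $H^1$-norm for $\omega_\epsilon$ is bounded. Stokes' theorem applied to $(dd^cu_\epsilon)^2\wedge\omega_\epsilon^{n-2}$, with cutoffs of small gradient, gives $\|dd^cu_\epsilon\|_2\le C\|\Delta_\epsilon u_\epsilon\|_2\le C$. A subsequence converges locally smoothly to a solution of $(1-\Delta)u'=f$ in $H^1$, which must be $u$. Fatou's lemma finishes this step.

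\emph{Step 2: $v=|\nabla u|$ is at most $A=\sup|\nabla f|$.} Split $\nabla^2u=H^++H^-$ into its $J$-invariant and anti-invariant parts, and put $b^\pm=|H^\pm|/\sqrt2$. By Step 1, $b^+\in L^2$. Since $|H^\pm e|=|H^\pm Je|$ for every vector $e$, we have $|\nabla v|\le b^++b^-$. Hence
\[|\nabla^2u|^2=2(b^+)^2+2(b^-)^2\ge2|\nabla v|^2-4b^+|\nabla v|.\]
Put $\sigma=\max(\log(v/A),0)$. Bochner's formula gives $\frac12\Delta v^2\ge|\nabla^2u|^2+v(v-A)$. So on $\{v>A\}$ we have
\begin{equation}\label{logv}
\Delta\sigma\ge-4b^+|\nabla\sigma|/v,\qquad\Delta v\ge v-A .
\end{equation}
By Proposition \ref{psi}, the ball of radius $e^{-C\psi(x)}$ about $x$ is relatively compact in $X^\circ$. The function $u(x)\cos y$ on $X^\circ\times\R$ is harmonic off the support of $f$. So the Cheng-Yau estimate gives $\sigma\le C\psi$.

Let $P_k(\sigma)=e^{2\sigma}-1$ on $[0,k]$, extended affinely as a $C^1$ function. Then $P_k^2/P_k'\le\min(2v^2/A^2,\,C_k\sigma^2)$. Multiplying the first inequality of \eqref{logv} by $\eta^2P_k(\sigma)$, we obtain
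\[\int\eta^2P_k'|\nabla\sigma|^2\le C\int_{v>A}\frac{P_k^2}{P_k'}\Bigl(|\nabla\eta|^2+\frac{(b^+)^2}{v^2}\Bigr).\]
The cutoff in $\psi$ contributes at most $C_k\int_{\{\psi>t,\,r<2s\}}|\nabla\psi|^2$, which tends to $0$. The cutoff in $r$ contributes $O(s^{-2})$. Letting finally $k\to\infty$, we get $\int_{v>A}|\nabla v|^2\le C\int(b^+)^2$.

So $\max(v-A,0)$ belongs to $H^1$. By \eqref{logv} it is a weak subsolution of $\Delta-1$, and therefore it vanishes.

\emph{Step 3.} Since $v$ is bounded and in $L^2$, we have $\int v^2|\nabla\eta|^2\to0$. Bochner's formula multiplied by $\eta^2$ then gives $\nabla^2u\in L^2$, so $v^2\in H^1$. The inequality
\[-\frac12\int\langle\nabla\zeta,\nabla v^2\rangle\ge\int\zeta\Bigl(\frac{(\Delta u)^2}{2n}+\langle\nabla u,\nabla\Delta u\rangle\Bigr)\]
now extends from $0\le\zeta\in C^\infty_c(X^\circ)$ to all $0\le\zeta\in H^1$. This verifies (R1).

By Bishop-Gromov, every ball of radius $s$ has measure at least $V\pi^ns^{2n}/n!$. So the null set $\hat X\setminus X^\circ$ is also $\mathcal H^{2n}$-null, and $\hat X$ is non-collapsed.
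\end{proof}

\subsection{Limit spaces}

Call a closed set \emph{negligible} if, on every bounded ball, the constant $1$ is a $W^{1,2}$-limit of Lipschitz functions with values in $[0,1]$ which vanish near the set. By Proposition \ref{psi}, $\hat X\setminus X^\circ$ is negligible. A locally bounded nonnegative subsolution, or a locally bounded harmonic function, extends as such across a negligible set.

\begin{lem}\label{lip}
A holomorphic function $h$ on $X$ is harmonic and locally Lipschitz on $\hat X$. The function $s=|h|e^{-\rho/2}$ satisfies
\[\sup(s+|\nabla s|)\le C(n,V)\|s\|_{L^2}.\]
\end{lem}

\begin{proof}
The first assertion follows from the preceding remark and (R2). On $X^\circ$, the functions $s$ and $s_1=|\partial h-h\partial\rho|e^{-\rho/2}$ satisfy $\Delta s\ge-Cs$ and $\Delta s_1\ge-Cs_1$ with $C=C(n)$ \cite[\S2]{DS1}. They are locally bounded, so these inequalities hold on $\hat X$. Since $\Delta s^2\ge cs_1^2-Cs^2$, the local $L^2$-norm of $s_1$ is controlled by that of $s$. Now apply the mean value inequality on unit balls.
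\end{proof}

The next lemma is an instance of Berndtsson's complex Pr\'ekopa theorem \cite{B98}.

\begin{lem}\label{conc}
For $0\ne f\in R_d$ with $d>0$, the function $t\mapsto\log\int_{|f|^2\le e^t}e^{-\rho}\mu$ is concave.
\end{lem}

\begin{proof}
Let $\chi\ge0$ be smooth and convex, with zero set $(-\infty,0]$ and bounded derivatives. Put $\Psi_t=\rho+\chi(\log|f|^2-t)$. The second derivative of $\log\int e^{-\Psi_t}\mu$ is the variance of $\chi'$ minus the mean of $\chi''$, for the probability measure proportional to $e^{-\Psi_t}\mu$. The function $\chi'(\log|f|^2-t)$ is $T_c$-invariant and $|\bar\partial\chi'|^2_{dd^c\Psi_t}\le\chi''$. By (H) the second derivative is $\le0$. Replace $\chi$ by $j\chi$ and let $j\to\infty$.
\end{proof}

Now let $(b_i,\rho_i)$ be normalized pairs, and put $X_i=X_{b_i}$. We pass to subsequences freely.

\begin{lem}\label{good}
Let $Y$ be a pointed limit of rescalings of the $\hat X_i$. Suppose that holomorphic functions $h_i$ vanishing on $X_i\setminus X_i^\circ$ converge locally uniformly to $h\not\equiv0$. Let $U$ be the set of regular points of $Y$ with $h\ne0$.

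Then $U$ is open, and the K\"ahler structures converge smoothly on $U$. The set $Y\setminus U$ is negligible, $U$ is connected, and $Y$ is the completion of $U$.
\end{lem}

\begin{proof}
The function $h_i$ vanishes on $\hat X_i\setminus X_i^\circ$, so (R3) applies on $\{h\ne0\}$. This gives the first assertion. The singular points in $\{h\neq0\}$ have codimension $\ge4$, so they can be cut off with small energy.

On a large ball, $P_i=\min(C-\log|h_i|,t)\ge1$ is superharmonic. Hence $\int\zeta^2|\nabla\log P_i|^2\le4\int|\nabla\zeta|^2$ for cutoffs $\zeta$. Let $P=\lim P_i$. The Lipschitz function $1-\log P/\log t$ vanishes near $\{h=0\}$ and has energy $O((\log t)^{-2})$. As $t\to\infty$, it tends to the indicator of $\{h\ne0\}$. By the Poincar\'e inequality, this indicator is $1$ almost everywhere. So $Y\setminus U$ is negligible.

Consequently, a bounded function on $U$ with $|\nabla u|\le1$ is locally Sobolev on $Y$, hence $1$-Lipschitz. Applying this to truncations of the intrinsic distance of $U$ gives the remaining assertions.
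\end{proof}

By Theorem \ref{rcd} and (R2), the $\hat X_i$ converge to a metric cone $Z$, whose squared radius we denote by $\rho$. The ideals of the $X_i$ are generated in bounded degree. A Jacobian minor times a coordinate therefore gives a homogeneous function $f_i\ne0$ of bounded degree which vanishes on $X_i\setminus X_i^\circ$. Normalized in $L^2(\{r<1\})$, the $f_i$ converge to some $f\not\equiv0$. Let $U\subset Z$ be given by Lemma \ref{good}. It is dilation invariant.

\begin{lem}\label{peak}
Let $z_i\in\hat X_i$ converge to $z\in Z$. There are arbitrarily large $k$ for which, along a subsequence, there are holomorphic functions $h_i$ on $X_i$ with
\[\bigl|\,|h_i|e^{-k\rho_i/2}-e^{-k\,d(z_i,\cdot)^2/2}\bigr|\le1/4\quad\text{on }\hat X_i .\]
\end{lem}

\begin{proof}
We first choose a tangent cone. Since $f\ne0$ almost everywhere, there are $t_0<t_1$ such that, for large $i$, the set $\{|f_i|^2\le e^{t}\}$ has Gaussian probability $\le1/4$ at $t=t_0$ and $\ge1/2$ at $t=t_1$. By Lemma \ref{conc}, the probability of $\{|f_i|\le\epsilon\}$ is then at most $C\epsilon^c$. So $a(s)=\sup_{B(z,s)}|f|$ satisfies $a(s)s^{-A}\to\infty$ as $s\to0$, for some $A$.

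Choose $s_j\to0$ at which $a(s)s^{-A}$ attains its maximum over $[s_j,1]$. Then $a(\lambda s_j)\le\lambda^Aa(s_j)$ for $1\le\lambda\le1/s_j$. So $f/a(s_j)$ converges, on a tangent cone $Y$ at $z$, to a function $h\not\equiv0$. Lemma \ref{good} applies to a diagonal sequence and shows that $h$ is harmonic.

Rescalings of $h$ at the vertex converge to the lowest term of its expansion in homogeneous harmonic functions. After changing the scales $s_j$ and the normalizing constants, we may thus assume that $h$ is homogeneous. The open set $U_Y$ of Lemma \ref{good} is then a cone.

We now use the construction of \cite[\S3]{DS1}. Fix a small $\epsilon>0$. Choose a cutoff $\beta$ on the link of $Y$, supported in a compact smooth domain $N$ in the link of $U_Y$. Choose also a cutoff $\zeta$ with compact support in $(0,\infty)$. We can arrange that $\beta\zeta(r_Y)$ is $\epsilon$-close to $1$ in $W^{1,2}(e^{-r_Y^2})$. By Dirichlet's approximation theorem, there is $m_0$ with the following property. Every closed real $1$-form on $N$, multiplied by some integer $1\le m\le m_0$, is $\epsilon$-close in $C^0$ to one with periods in $2\pi\Z$.

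We claim that for large $j$, and then for all large $i$, the conclusion holds with $k=ms_j^{-2}$ for some $m\le m_0$. Otherwise, choose a counterexample $i=i(j)$ so large that the spaces $s_j^{-1}\hat X_{i}$, with the normalized $f_i$, converge to $(Y,h)$. Transplant a sufficiently long annulus over $N$ to $X_i$, by Lemma \ref{good}.

The $1$-form $d^c(s_j^{-2}\rho_i-r_Y^2)$ has exterior derivative tending smoothly to $0$. So it is closed up to a term tending to $0$. Hence there are $m\le m_0$ and a circle-valued function $e^{\sqrt{-1}\phi}$ with the following property. For $k=ms_j^{-2}$ and $r'=\sqrt m\,r_Y$, in the metric $kg_i$,
\[|d^c(k\rho_i-r'^2)-d\phi|\le\epsilon/r'+o(1).\]
The function $\beta\,\zeta(r')\,e^{\sqrt{-1}\phi}\,e^{(k\rho_i-r'^2)/2}$ therefore has $\bar\partial$ of norm $O(\epsilon)$ in $L^2(e^{-k\rho_i})$. By (H), its holomorphic projection $h_i$ satisfies the desired estimate in $L^2(kg_i)$, with $O(\epsilon)$ in place of $1/4$.

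By Lemma \ref{lip}, applied to the potential $k\rho_i$, the function being estimated is uniformly Lipschitz. So the pointwise estimate holds if $\epsilon$ is small in terms of $n$ and $V$. This contradiction proves the claim.
\end{proof}

\subsection{Compactness}

\begin{Thm}\label{cpt}
Every sequence of normalized pairs $(b_i,\rho_i)$ has a subsequence which converges to a normalized pair $(b,\rho)$ in the following sense.
\begin{enumerate}
\item $b_i\to b$, and $\rho_i(x_i)\to\rho(x)$ whenever $x_i\in X_{b_i}$ converges to $x$ in $\C^N$.
\item Generators $\Omega_i$ with $|\Omega_i|^{2/l}=(dd^c\rho_i)^n$ converge near $X_b^\circ$ to a generator with the same property.
\item $\hat X_{b_i}\to\hat X_b$ in the pointed measured Gromov-Hausdorff sense, together with the coordinates and the Reeb flows.
\end{enumerate}
Moreover, for every K-polystable $X$, Calabi-Yau potentials are continuous and the natural map $\hat X\to X$ is a homeomorphism.
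\end{Thm}

\begin{proof}
\emph{Step 1: the limit ring.} By Lemma \ref{lip}, orthonormal bases of all the $R(X_i)_d$ converge locally uniformly. Their limits span a graded ring $A=\bigoplus A_d$ of locally Lipschitz functions on $Z$, with the same Hilbert function. These functions are holomorphic on the connected set $U$, so $A$ is a domain.

Homogeneous components are orthogonal on balls about the vertex. So any locally uniform limit of holomorphic functions on the $X_i$ is a locally uniformly convergent sum of elements of the $A_d$.

Let $z\ne z'$ in $Z$ with $r(z')\le r(z)$. For large $k$, Lemma \ref{peak} gives such a limit $h$ with $|h(z')|<|h(z)|$. Hence $A$ separates the points of $Z$.

Next let $h$ be holomorphic on $U$ and homogeneous of degree $d\ge0$, with $|h|\le Cr^d$. Cut it off near $Z\setminus U$ and near infinity, transplant it to $X_i$, and apply (H) with $\Psi=\rho_i$. This exhibits $h$ as a limit of holomorphic functions, so $h\in A_d$. Every homogeneous fraction which is integral over $A$ is such a function. Hence $A$ is normal.

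\emph{Step 2: finite generation.} We use Skoda's theorem as in \cite{Li12}. By Step 1, there is $D'$ such that the map $F_i$ formed by the basis elements of degrees in $(0,D']$ satisfies $|F_i|\ge c>0$ on $\{r=1\}$ for large $i$. Let $d>(n+2)D'$. By (S), each basis element of $R(X_i)_d$ equals $\sum_jF_{i,j}h_{i,j}$ with $h_{i,j}$ bounded in $L^2(\{r<1\})$. We may take the $h_{i,j}$ homogeneous and pass to the limit. So $A$ is generated in degrees $\le(n+2)D'$.

Enlarge $D'\ge D$ so that $F=\lim F_i$ generates $A$, and put $W=\Spec A$. This is a normal $n$-dimensional variety with a $T$-action. The ideals of the $F_i(X_i)$ converge degree by degree to that of $W$. So $F_i(X_i)\to W$ in the Hilbert scheme.

\emph{Step 3: $F\colon Z\to W$ is a homeomorphism.} The map is continuous, proper and injective. On $U$ it is holomorphic, hence an open embedding. The closed set $F(Z\setminus U)$ has Hausdorff dimension $\le2n-2$, since it lies in the union of the divisor $\{f=0\}$ and a locally Lipschitz image of a set of dimension $\le2n-4$. Its complement in $W^\circ$ is therefore connected, and $F(U)$ is open and closed in this complement. So $F(Z)$ is dense, and hence $F(Z)=W$.

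It follows that $x_i\to F^{-1}(x)$ whenever $F_i(x_i)\to x$. So the functions $\rho_i$ and the Reeb flows converge.

\emph{Step 4: $W$ is K-polystable} (cf.\ \cite{DS2,HaS}). Near a smooth point of $W$, the $F_i(X_i)$ are graphs converging smoothly to $W$, and $\rho_i\to\rho$ uniformly. In these charts $(dd^c\rho_i)^n$ has density $e^{u_i}$ with $u_i$ pluriharmonic. Its mass is bounded, and $u_i\ge-C$ because the $F_i$ are uniformly Lipschitz. By Harnack's inequality the $u_i$ converge.

So the $\Omega_i$ converge to a nowhere vanishing section $\Omega$ of $lK_{W^\circ}$ of degree $ln$. Being homogeneous, $\Omega$ is algebraic. Also $\rho$ is psh, and $(dd^c\rho)^n=|\Omega|^{2/l}$ has locally finite mass. Thus $W$ is klt and $\rho$ is a continuous Calabi-Yau potential. By Theorem \ref{ytd}, $W$ is K-polystable.

In particular, $A$ is generated in degrees $\le D$, and we may take $D'=D$. By \S\ref{sec:mod}, $b_i\to b$ in $B$ with $X_b=W$. Removing a closed set of codimension $\ge2$ from the Riemannian manifold $W^\circ$ does not change distances. So $\hat W$ is the completion of $U$, which is $Z$. This proves (1)--(3). The last assertion is the case of a constant sequence.
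\end{proof}

\subsection{Comparison of the topologies}

\begin{Thm}\label{homeo}
The map $[X]\mapsto(S(X),\text{Reeb flow})$ is a homeomorphism of $M_{n,V}$ onto its image.
\end{Thm}

\begin{proof}
Let $p_i\to p$ in $M$, and lift $p_i$ to $b_i\in B_0$. By Theorem \ref{cpt}, any subsequence has a further subsequence along which $b_i\to b\in B_0$ and the links converge with their flows. Since $q(b)=p$, the map is continuous.

For injectivity, we show that $R_d$ is the space of harmonic functions $h$ on $\hat X$ with $h\circ\delta_\lambda=\lambda^dh$ and $h\circ\phi_t=e^{\sqrt{-1}td}h$. Elements of $R_d$ have these properties by Lemma \ref{lip}. Conversely, for such an $h$, the function $\bar\partial^*\bar\partial h$ computed with the weight $e^{-\rho}$ is a combination of $\Delta h$ and $(r\partial_r+\sqrt{-1}\xi)h$. Both vanish. Integration by parts with cutoffs gives $\bar\partial h=0$.

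So the metric space and its flow determine the graded ring $R$. A continuous injection from a compact space to a metric space is a homeomorphism onto its image.
\end{proof}

\section{Weil-Petersson current}

\subsection{The CM $\R$-line bundle and its metric}

Let $\overline B\subset\bH$ be the reduced closure of the image of $B$. Let $\cR_d$ be the $G$-equivariant vector bundle on $\overline B$ with fibres $R_d$. Following \cite[\S2.3]{Od}, consider
\begin{align*}
F(t)&=\sum e^{-td}\operatorname{rk}\cR_d=Vt^{-n}+a_1t^{1-n}+\cdots,\\
\cL(t)&=\sum e^{-td}\det\cR_d=\beta_0t^{-n-1}+\beta_1t^{-n}+\cdots.
\end{align*}
The Koszul complex of the coordinates is exact in all but finitely many weights. So the coefficients of $\cL$ lie in a fixed finite-dimensional subspace of ${\rm Pic}^G(\overline B)\otimes\R$, and they vary continuously when $\xi$ is replaced by a nearby $\xi'\in{\rm Lie}(T_c)$. The order of the pole is given by \cite{KM} for rational $\xi'$, and by continuity in general.

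Up to a positive constant, which we ignore, the CM $\R$-line bundle is $(n-1)a_1\beta_0-nV\beta_1$. Let $l\lambda_H$ be the line bundle on $B$ spanned by $\Omega$, and put
\[\Lambda=\beta_0/(nV),\qquad\lambda=\lambda_H/n-\Lambda .\]

\begin{lem}\label{num}
For a family over a smooth projective curve, $(n-1)a_1\beta_0-nV\beta_1$ has the same degree as $\frac12n^2V^2\lambda$.
\end{lem}

\begin{proof}
Let $\cL_j$ be the series of degrees of the graded pieces of $\mathcal O(jK)$, where $K$ is the relative canonical divisor. Sheaves supported in codimension $2$ contribute $O(t^{1-n})$. So $\cL_j$ is affine in $j$ modulo $O(t^{1-n})$. Since $\cL_l=e^{-lnt}(\cL+lF\lambda_H)$, we get
\[\cL_1=\cL-nt\cL+F\lambda_H+O(t^{1-n}).\]
The fibres are Cohen-Macaulay, so graded duality gives $\cL_1(t)=(-1)^{n+1}\cL(-t)$. Hence $2\beta_1=n\beta_0-V\lambda_H$. The same argument for ranks gives $2a_1=nV$. Substituting these two identities proves the lemma.
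\end{proof}

For a holomorphic disc $b\colon\Delta\to\overline B$, let $\X\subset\Delta\times\C^N$ be the family, with projection $\pi$ and fibres $X_\tau$. Potentials on $\X$ are required to be psh in all variables. A potential is \emph{smooth} if it is the restriction of a potential on $\Delta\times\C^N$ which is smooth off $z=0$. For such a $\rho$ we put
\[\Theta(\rho)=\frac{1}{n(2\pi)^nV}\,\pi_*\bigl(1_{\{\rho<1\}}(dd^c\rho)^{n+1}\bigr)\ge0 .\]

\begin{lem}\label{chow}
The $\R$-line bundle $\Lambda$ has a continuous metric, with local weights $\chi$, such that $\hat\bE_b(\rho)=\bE_b(\rho)+\chi(b)$ has the following properties.
\begin{enumerate}
\item $dd^c_\tau\,\hat\bE_{b(\tau)}(\rho_\tau)=\Theta(\rho)$ for every smooth potential over a disc.
\item Each $g\in G$ maps the metric on $\Lambda_b$ of weight $\hat\bE_b(\rho\circ g)$ to the metric on $\Lambda_{gb}$ of weight $\hat\bE_{gb}(\rho)$.
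\end{enumerate}
\end{lem}

\begin{proof}
By Stokes' theorem and the cocycle property of $\bE$, it suffices to treat $\rho=\rho_0$. Replace $\xi$ by a nearby rational $\xi'$, keeping the unit sphere as $\{\rho_0=1\}$. Then $\Lambda^{\xi'}$ is the normalized Deligne pairing, or Chow bundle, of the family of projective quotients \cite{KM}. Its Deligne metric is continuous and satisfies (1) and (2) \cite{Zh}.

Fix smooth metrics on a basis of the finite-dimensional space containing all the $\Lambda^{\xi'}$. The Deligne metric differs from the resulting reference metric by a continuous function $u_{\xi'}$ on $\overline B$. We normalize $u_{\xi'}$ to vanish at a chosen point of each connected component.

Let $\eta$ be the standard contact form of the unit sphere. Up to a constant depending continuously on $\xi'$, the form $\Theta^{\xi'}(\rho_0)$ is the fibre integral of the nonnegative measure $\eta\wedge(d\eta)^n/\eta(\xi')^{n+1}$. Fix a rational $\xi_1$ and $\epsilon>0$. For $\xi',\xi''$ close enough to $\xi$, we therefore have $\pm(\Theta^{\xi'}-\Theta^{\xi''})\le\epsilon\,\Theta^{\xi_1}$.

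So both functions $\pm(u_{\xi'}-u_{\xi''})+\epsilon u_{\xi_1}$ are $C\epsilon\,\omega_{\rm FS}$-psh on a resolution of each irreducible component of $\overline B$. Their maxima exceed their means by $O(\epsilon)$. Hence the oscillation of $u_{\xi'}-u_{\xi''}$ is $O(\epsilon)$. Thus $u_{\xi'}$ converges uniformly as $\xi'\to\xi$, and (1) and (2) pass to the limit.
\end{proof}

\begin{lem}\label{approx}
Let $\rho$ be a continuous potential on $X_b$, $b\in B$, or on a family $\X$ over a disc in $B$. Over any smaller disc, $\log\rho$ is a uniform limit of logarithms of smooth potentials.
\end{lem}

\begin{proof}
The compact set $K=\{\rho\le1,\ |\tau|\le s\}$ is holomorphically convex \cite{Nar}. Let $x$ lie over $|\tau|\le s$ with $\rho(x)=1+\epsilon$, and take $t<1$ with $\delta_tx\notin K$.

Suppose that $|f(x)|\le\sup_K|f|$ for all homogeneous $f$. Expanding any holomorphic $f$ in homogeneous terms, we get $|f(\delta_tx)|\le(\sum_dt^d)\sup_K|f|$. Applied to powers of $f$, this contradicts holomorphic convexity.

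By compactness, there are thus finitely many homogeneous $f_j$, of degrees $d_j>0$, with $\rho/(1+\epsilon)\le\max|f_j|^{2/d_j}\le\rho$. They are polynomials in $z$. A regularized maximum of the $\log|f_j|^{2/d_j}$ and of $\log\rho_0-C$ gives the approximation.
\end{proof}

For K-polystable $b$ and a local frame $\Omega_b$ of $l\lambda_H$, we put
\[\bD_b=\bL_b-\hat\bE_b,\qquad\Phi(b)=\min_\rho\bD_b(\rho).\]
The minimum is attained at the Calabi-Yau potentials.

\begin{prop}\label{cont}
The bundle $\lambda$ descends to an $\R$-line bundle $\lambda_M$ on $M$, and $\Phi$ is the weight of a continuous metric on $\lambda_M$.
\end{prop}

\begin{proof}
By Lemma \ref{chow} (2), $\Phi$ defines a $G$-invariant metric on $\lambda$ over the closed orbits. So their stabilizers act on $\lambda$ by characters of absolute value one. These are rational linear conditions on the coefficients of $\lambda$. Hence $\lambda$ is a real combination of line bundles on which the stabilizers act trivially, and such bundles descend.

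The set $B_0$ is compact by Theorem \ref{cpt}, so it suffices to check continuity along a convergent sequence of normalized pairs. The terms $\bL$ converge by Theorem \ref{cpt} (2), since $\int_{\rho_i<1}(dd^c\rho_i)^n$ is constant. For $\bE$, approximate the limit potential by a smooth $\rho'$. By Theorem \ref{cpt} (1), $\rho'$ also approximates $\rho_i$ for large $i$. Finally, $\bE_b(\rho')$ is continuous in $b$, being the integral of a smooth form over the cycles of a flat family.
\end{proof}

\begin{defn}
The \emph{Weil-Petersson current} is $\omega_{\rm WP}=dd^c\Phi$.
\end{defn}

Suppose that Calabi-Yau potentials vary smoothly in a family with smooth links, and scale them so that $\bL=0$. Then $\omega_{\rm WP}$ is a positive multiple of the fibre integral of $-\eta\wedge(d\eta)^n$, where $\eta=d^c\log\rho$. This is the Fujiki-Schumacher formula \cite{FS}, which explains the name.

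\subsection{Strict subharmonicity}

Fix a compact neighbourhood $\Gamma$ of the identity in $G$, and put $\cK=\Gamma B_0$. Theorem \ref{cpt} has two consequences for $b\in\cK$. First, there is $C_0$ such that $X_b$ has a Calabi-Yau potential between $C_0^{-1}\rho_0$ and $C_0\rho_0$. Second, on each $R_d$, the $L^2$-norm of the probability measure proportional to $\mu|_{\{\rho_0<1\}}$ is uniformly equivalent to the quotient norm from $\C[z]_d$.

Let $w$ be a holomorphic embedding of an open set $M'\subset M$ in some $\C^s$, and let $M''\Subset M'$. We also write $w$ for $w\circ q$.

A disc in $B$ is \emph{equisingular} if its family has a $T$-equivariant simultaneous log resolution, given by blowing up a homogeneous ideal whose zero set is the complement of $\bigcup X_\tau^\circ$. By generic smoothness and Noetherian induction on $B$, every disc is locally equisingular off a discrete set.

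\begin{prop}\label{strict}
There is $c>0$ with the following property. Let $b\colon\Delta\to\cK\cap q^{-1}(M'')$ be an equisingular disc, and let $\rho$ be a smooth potential with $(8C_0)^{-1}\rho_0\le\rho\le8C_0\rho_0$ on $\X$. Then $\bL_{b(\tau)}(\rho_\tau)-c|w(b(\tau))|^2$ is subharmonic.
\end{prop}

\begin{proof}
We work at $\tau=0$, and write $X=X_0$ and $\bL''=\partial_\tau\partial_{\bar\tau}\bL$. Choose $p\ge n$ so large that $\Psi=\rho^p$ is $C^3$ on $\Delta\times\C^N$. Put $\nu=e^{-\Psi}\mu$. Its mass $I(\tau)$ is $\mu\{\rho_\tau<1\}$ times a constant between $1/2$ and $1$. We write $\langle\cdot\rangle$ for averages with respect to $\nu$.

\emph{Step 1: the curvature formula.} Call a $(1,0)$-lift $\mathsf v$ of $\partial_\tau$ \emph{tame} if it is $T_c$-invariant, is a smooth section of the logarithmic tangent bundle of the resolution, and is dilation invariant for large $\rho_0$. Tame lifts exist, by a partition of unity and averaging.

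In local coordinates, write $\mathsf v=\partial_\tau+\mathsf v^k\partial_k$ and $\nu=e^{-\Psi'}|dy|^2$. Here $\Psi'-\Psi$ is pluriharmonic. Put
\[a=\partial_k\mathsf v^k-\mathsf v\Psi',\qquad A^k_{\bar j}=\partial_{\bar j}\mathsf v^k .\]
Then $\partial_\tau I=\int a\,\nu$ and $\partial_{\bar\tau}\partial_\tau I=\int(\bar{\mathsf v}a+|a|^2)\,\nu$. Direct differentiation gives
\[\bar{\mathsf v}a={\rm div}_\nu\bigl((\bar{\mathsf v}\,\mathsf v^k)\partial_k\bigr)-\tr(A\bar A)-\partial\bar\partial\Psi(\mathsf v,\bar{\mathsf v}).\]
The vector field in the first term is logarithmic, while $\nu$ has klt singularities and rapid decay. So that term integrates to zero. As $\Psi$ is psh, every tame lift satisfies
\begin{equation}\label{curv}
n\bL''\ge\langle\tr(A\bar A)\rangle-\bigl\langle|a-\langle a\rangle|^2\bigr\rangle .
\end{equation}

\emph{Step 2: choice of the lift.} As in \cite{B15}, we use an auxiliary K\"ahler metric unrelated to $\Psi$. Define $\omega_c$ on the total space by \eqref{compl}, using generators of the ideal which is blown up. Let $\beta$ be the $(0,1)$-form $\iota_{\mathsf v}\omega_c|_{X^\circ}$. Since $\omega_c$ is closed, $\bar\partial\beta$ is a constant multiple of the skew part of $A$ with its index lowered. Hence
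\[\tr(A\bar A)\ge|A|^2-C|\bar\partial\beta|^2,\]
where norms are taken for $\omega_c$. Locally on the resolution, $\omega_c$ is bounded in a logarithmic frame. On the fibre it dominates $|\gamma|^{-3}$ times a smooth metric. So $|A|$ and $|\beta|$ grow at most logarithmically along the exceptional divisor, and polynomially at infinity. Thus $\beta$ and $\bar\partial\beta$ belong to $L^2(\nu)$.

Fix $\epsilon>0$. Subtracting a compactly supported vertical field from $\mathsf v$, we replace $\beta$ by $(1-\zeta)\beta$, for an invariant cutoff $\zeta$. By completeness, we can arrange that $\langle|\bar\partial\beta|^2\rangle<\epsilon$.

Next add $\nabla^{1,0}h$ to $\mathsf v$, for an invariant $h\in C_c^\infty(X^\circ)$. This preserves $\bar\partial\beta$ and changes $a$ by $-\bar\partial^*\bar\partial h$. An invariant $L^2$ function orthogonal to all such $\bar\partial^*\bar\partial h$ is holomorphic, by completeness, and hence constant. So we can also make the variance of $a$ less than $\epsilon$. Now \eqref{curv} gives
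\[\langle|A|^2\rangle\le n\bL''+C\epsilon .\]

\emph{Step 3: motion in the Hilbert scheme.} The functions $u_j=\mathsf vz_j$ satisfy $|\bar\partial u_j|\le|A|$, because $\omega_c\ge dd^c|z|^2$. Apply (H) with the weight $\Psi+2|z|^2+\kappa(\gamma)$. This weight is at least $\Psi$, and it is uniformly bounded on $\{\rho<1\}$. We get holomorphic functions $h_j$, of the same degree as $z_j$, with
\[\int_{\rho<1}|u_j-h_j|^2\mu\le C(\bL''+\epsilon)\,\mu\{\rho<1\}.\]
The $h_j$ are linear in the coordinates, so they define an element of ${\rm Lie}(G)$.

Let $P_\tau\in\C[z]_d$ be a holomorphic family of polynomials vanishing on $X_\tau$. Applying $\mathsf v$ gives $\dot P+\sum u_j\partial_jP=0$ on $X^\circ$. Therefore
\[\dot P+\sum h_j\partial_jP=\sum(h_j-u_j)\partial_jP .\]
As a function of $P$, the left side is $b'(0)$ plus a tangent vector to the $G$-orbit, viewed in the tangent space of the Grassmannian in degree $d$. By the equivalence of norms on $\cK$, this sum has squared length at most $C(\bL''+\epsilon)$. Only finitely many $d$ are needed.

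The map $w$ is $G$-invariant, and locally it extends holomorphically to the product of Grassmannians. So $|(w\circ b)'(0)|^2\le C(\bL''+\epsilon)$, with $C$ independent of the disc, of $\rho$ and of $\epsilon$. Let $\epsilon\to0$.
\end{proof}

\subsection{Positivity}

\begin{Thm}\label{wp}
With $c$ as in Proposition \ref{strict}, the function $\Phi-c|w|^2$ is psh on $M''$. Consequently, $\omega_{\rm WP}$ is a K\"ahler current with continuous potentials. It represents the CM class, and the CM $\R$-line bundle is ample.
\end{Thm}

\begin{proof}
By \cite{FN}, it suffices to show that $\Phi-c|w|^2$ is subharmonic along every holomorphic disc $p\colon\Delta\to M''$. The function is continuous, so we may ignore discrete subsets of $\Delta$.

\begin{Claim}\label{lift}
Off a discrete set, $p$ lifts locally to a holomorphic disc in $\cK$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{lift}]
The dimension and the number of components of the stabilizer of the closed orbit are constructible functions on $M$. So they are constant along $p$ off a discrete set. Let $\tau_0$ lie outside this set, and choose $b_0\in B_0$ over $p(\tau_0)$.

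Let $H$ be the stabilizer of $b_0$, and let $N$ be an \'etale slice at $b_0$ \cite{Lun}. Near $p(\tau_0)$, the space $M$ is $N/\!/H$. The closed $H$-orbit over $p(\tau)$ has a stabilizer of the same dimension and number of components as $H$, so it is a fixed point. Since $N^H\to N/\!/H$ is a closed embedding, $p$ lifts to a holomorphic disc $b(\tau)\in N^H$.

Let $\tau_i\to\tau_0$, and choose $b_i\in B_0$ over $p(\tau_i)$. After passing to a subsequence and applying a unitary element, we have $b_i\to b_0$. So $b_i=g_is_i$ with $g_i\to1$ and $N\ni s_i\to b_0$. The point $s_i$ has a closed orbit and lies over $p(\tau_i)$, so $s_i=b(\tau_i)$. Hence $b(\tau)\in\cK$ for $\tau$ near $\tau_0$.
\end{proof}

We may thus assume that $p$ lifts to an equisingular disc $b$ in $\cK$. We prove the sub-mean inequality on every sufficiently small disc about a given point. We rescale that disc to be the unit disc $\Delta$, and fix $\epsilon>0$.

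\emph{Boundary data.} For each $\tau\in\partial\Delta$, Lemma \ref{approx} gives a smooth strictly psh potential $\rho'$ with $\bD_\tau(\rho')<\Phi(\tau)+\epsilon$ and $(2C_0)^{-1}<\rho'/\rho_0<2C_0$ on $X_\tau$. These inequalities persist on an arc about $\tau$. Take finitely many such arcs, and interpolate the logarithms over very short intervals. We get a smooth family $\rho^\partial_\tau$, $\tau\in\partial\Delta$, with the same bounds, such that the mean of $\bD_\tau(\rho^\partial_\tau)-\Phi(\tau)$ is at most $2\epsilon$.

\emph{The envelope.} Let $\mathcal F$ be the set of continuous potentials $\rho\ge(2C_0)^{-1}\rho_0$ on $\X|_{\overline\Delta}$ which equal $\rho^\partial$ over $\partial\Delta$. It is not empty: extend $\rho^\partial$ smoothly, multiply by $e^{C(|\tau|^2-1)}$ with $C$ large, and take the maximum with $(2C_0)^{-1}\rho_0$.

Each point of the central fibre with $\rho_0=1$ has a neighbourhood in $\X\cap\{\rho_0<2\}$ which is a finite cover of the product of a $\tau$-disc and a ball. Since our disc is small, every point of $\X$ with $\rho_0=1$ thus lies on a curve in $\{\rho_0<2\}$ with boundary over $\partial\Delta$. The maximum principle gives $\rho\le4C_0\rho_0$ for all $\rho\in\mathcal F$.

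By Choquet's lemma, there is a sequence $\rho_j\in\mathcal F$ which increases almost everywhere to the regularized supremum $\rho_\infty$ of $\mathcal F$. On a small ball in the smooth locus of $\X$, replace $\rho_j$ by the continuous solution of the homogeneous Monge-Amp\`ere equation. Call the result $\tilde\rho_j$. The supremum of $t^{-2}\tilde\rho_j\circ\delta_t\circ k$ over $t>0$ and $k\in T_c$ belongs to $\mathcal F$. So $\rho_j\le\tilde\rho_j\le\rho_\infty$. By monotone convergence, $(dd^c\rho_\infty)^{n+1}=0$, and $(dd^c\rho_j)^{n+1}\to0$ weakly.

\emph{The inequality.} Write $\mathcal P$ for the Poisson integral. The functions $e_j(\tau)=\hat\bE_\tau(\rho_j)$ are continuous on $\overline\Delta$, bounded, and increasing in $j$. By Lemmas \ref{chow} and \ref{approx}, they are subharmonic and $dd^ce_j\to0$. So $\lim e_j$ agrees almost everywhere with a harmonic function. This function dominates $e_1$, and hence it dominates $\mathcal P[\hat\bE(\rho^\partial)]$.

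By Proposition \ref{strict} and Lemma \ref{approx}, $\bL_\tau(\rho_j)-c|w|^2$ is subharmonic. Since $\Phi(\tau)\le\bD_\tau(\rho_j)$, we get
\[\Phi-c|w|^2\le\mathcal P[\bL(\rho^\partial)-c|w|^2]-e_j .\]
Letting $j\to\infty$ gives $\Phi-c|w|^2\le\mathcal P[\bD(\rho^\partial)-c|w|^2]$ almost everywhere, and so at $0$ by continuity. Letting $\epsilon\to0$ proves the sub-mean inequality.

Thus $\lambda_M$ has a metric with continuous strictly psh weights, and so do the nearby $\Q$-line bundles. These are ample by Grauert's criterion (cf.\ \cite{Nar}), so $\lambda_M$ is ample. Every curve in $M$ lifts to the moduli stack after a finite cover \cite[Theorem A.8]{AHLH}. By Lemma \ref{num}, $\lambda_M$ is therefore numerically a positive multiple of the CM $\R$-line bundle. As $M$ is projective, the same holds for their classes in $H^2(M,\R)$.
\end{proof}

\begin{cor}
Consider the smooth compact Sasaki-Einstein $(2n-1)$-manifolds of volume density $V$, with their Reeb flows. Their Gromov-Hausdorff closure is homeomorphic to a union of irreducible components of the projective space $M_{n,V}$ of moduli. On this union, $\omega_{\rm WP}$ is a K\"ahler current with continuous potentials.
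\end{cor}

\begin{proof}
The cones which are singular away from the vertex form a closed $G$-invariant subset of $B$. So the smooth links form a Zariski open subset of $M$. Now apply Theorems \ref{homeo} and \ref{wp}.
\end{proof}

\section{Discussions}

\subsection{Boundary divisors}
We have not treated the log Fano cones of \cite{Od}. The integral bound in Proposition \ref{psi} uses that the removed set has codimension at least two, and it fails along a divisor. Cone angles along a boundary would need an additional gradient estimate there.

\subsection{Intrinsic description}
The proof of Theorem \ref{homeo} recovers the cone from the metric space $S(X)$ and its flow. We do not characterize intrinsically which RCD spaces with a flow arise in this way. We also make no claim on the regularity of the potentials of $\omega_{\rm WP}$ beyond continuity.

\end{document}
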